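\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Local characteristics do not determine\\ the Cauchy-driven motion}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Ornstein-Uhlenbeck-Cauchy process has a cutoff-independent forward drift, although it has no mean. We extend this property to every Borel force of linear growth, in any dimension. We then show that the local characteristics need not determine the process. For $d\geq2$, a time-independent, divergence-free force bounded by $3$ can produce two different Feller processes. With linear friction added, they have different stationary densities. For $d=1$, uniqueness fails for a time-dependent force of the same size. Thus the equation with additive Cauchy noise and bounded measurable drift is not weakly well posed. No such example exists among forces of amplitude less than $1$, or among time-independent forces on the line.
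\end{abstract}

\section{Local characteristics of the Cauchy-driven motion}

Let $B_t$ be the Cauchy process in $\R^d$, normalized by $E[e^{i\xi\cdot B_t}]=e^{-t|\xi|}$. Its generator is $-|\nabla|$ and its L\'evy measure is $\nu(dy)=c_d|y|^{-d-1}dy$, with $c_1=1/\pi$. We study the equation
\be\label{sde}
dV_t=F(t,V_t)\,dt+dB_t,\qquad |F(t,v)|\leq K(1+|v|),
\ee
where the force $F$ is a Borel function. Solutions are understood in the weak sense and are not assumed to be Markovian. Equivalently, they solve the martingale problem for $L_F=-|\nabla|+F\cdot\nabla$.

Since $V_t$ has no mean, its local moments require a cutoff $\delta>0$. For a solution started from $v$ at time $s$, put $Y_t=V_{s+t}-v$ and
\be\label{loc}
b_\delta(s,v)=\lim_{t\downarrow0}\frac1tE[Y_t;\,|Y_t|\leq\delta],\qquad
D_\delta(s,v)=\lim_{t\downarrow0}\frac1tE[Y_t\otimes Y_t;\,|Y_t|\leq\delta].
\ee
The third local characteristic is the jump intensity, the vague limit of $t^{-1}P(Y_t\in dy)$ on $\R^d\setminus\{0\}$.

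For $d=1$ and $F=-\lambda v$, Garbaczewski \cite{G} (see also \cite{GO}) obtained $b_\delta=-\lambda v$ and $D_\delta=2\delta/\pi$ from the explicit transition density. Small-time limits of this kind are now available for wide classes of Feller processes with continuous coefficients \cite{KS}. For a rough force there are two questions: whether the limits exist, and whether they determine the motion.

With Brownian noise, or stable noise of index $\alpha>1$, any bounded measurable force determines the law of the process (see \cite{CW} for the stable case). For $\alpha<1$ even a H\"older continuous force may fail to do so \cite{TTW}. The Cauchy case is critical, because both terms of $L_F$ have order one. Here uniqueness is known for continuous forces \cite{TTW,Ko,CMP} and for small ones \cite{T1,Ko}. For arbitrary bounded forces one has the H\"older estimate of Silvestre \cite{Si} and the recent occupation estimate of Hao and Zhang \cite{HZ}, which yields existence. To our knowledge, uniqueness in this class has remained undecided.

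We answer the first question positively in Claim A below. Our main result, Claim D in Section 4, answers the second one negatively.

We begin with the occupation estimate. Let $V_t=V_0+\int_0^t\beta_r\,dr+B_t$, where $\beta$ is progressively measurable and $|\beta|\leq M$. Then there are finite $p>d+1$ and $C$, depending only on $d$ and $M$, such that
\be\label{kry}
E\int_0^T|f(t,V_t)|\,dt\leq C\,T^{1-(d+1)/p}\,\|f\|_{L^p((0,T)\times\R^d)}.
\ee
An estimate of this type is proved in a much more general kinetic setting in \cite{HZ}, by means of a Cauchy extension and convex functionals like those below. We include a short derivation for our case.

Let $\Pi_y$ be the density of $B_y$, that is, the Poisson kernel of the half-space $y>0$. Put
\[
U=E[\Pi_y(v-V_t)],\qquad W=E[\beta_t\Pi_y(v-V_t)],\qquad w=W/U .
\]
Then $|w|\leq M$, both $U$ and $W$ are harmonic in $(v,y)$, and It\^o's formula gives $\partial_tU=\partial_yU-\nabla\cdot W$. Write $\bar\nabla=(\nabla,\partial_y)$ and let $\bar\Delta$ be the corresponding Laplacian. For $1<q\leq4/3$ we have
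\[
|\bar\nabla^jU|+|\bar\nabla^jW|\leq C_jy^{-j}U,\qquad \int U^qdv\leq Cy^{-d(q-1)},
\]
which justifies the integrations by parts that follow. Set $\kappa=q(q-1)$ and define four functions of $(t,y)$:
\begin{gather*}
\Phi=\int U^qdv,\qquad \Psi=\int U^q|w|^2dv,\\
I=\int_y^\infty\!\!\int U^{q-2}|\bar\nabla U|^2dv\,dy',\qquad
J=\int_y^\infty\!\!\int U^q|\bar\nabla w|^2dv\,dy'.
\end{gather*}
Harmonicity gives $\bar\Delta U^q=\kappa U^{q-2}|\bar\nabla U|^2$ and
\[
\bar\Delta(U^qw_j^2)=\kappa U^{q-2}w_j^2|\bar\nabla U|^2+4(q-1)U^{q-1}w_j\bar\nabla U\cdot\bar\nabla w_j+2U^q|\bar\nabla w_j|^2 .
\]
The last expression is at least $U^q|\bar\nabla w_j|^2$, because $4(q-1)^2\leq\kappa$. Hence $-\partial_y\Phi=\kappa I$ and $-\partial_y\Psi\geq J$. Next,
\[
\partial_y\int w\cdot\nabla U^q\,dv=\int\big[\partial_yw\cdot\nabla U^q-(\nabla\cdot w)\,\partial_yU^q\big]dv,
\]
so that $|\int w\cdot\nabla U^qdv|\leq q\sqrt{dIJ}$. Therefore
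\[
\partial_t\Phi=\partial_y\Phi+(q-1)\int w\cdot\nabla U^qdv
\leq\frac\kappa2(dJ-I)\leq\frac12\,\partial_y(\Phi-\kappa d\,\Psi).
\]
Choose $q$ so close to $1$ that $\kappa dM^2\leq1/2$ and $d(q-1)<1$. Integration over $0<t<T$, $y_0<y<T$ yields
\[
\frac14\int_0^T\Phi(t,y_0)\,dt\leq\frac12\int_0^T\Phi(t,T)\,dt+\int_0^T\Phi(0,y)\,dy\leq CT^{1-d(q-1)}.
\]
Letting $y_0\downarrow0$, we find that $P(V_t\in dv)\,dt$ has a density in $L^q$. H\"older's inequality gives (\ref{kry}) with $p=q/(q-1)$.

The estimate applies to a solution of (\ref{sde}) up to its exit from any ball, since we may switch the force off afterwards. In particular, no solution spends positive time in a set of Lebesgue measure zero.

Another consequence is the following \emph{stability property}. Let $F_n\to F$ almost everywhere, with a common constant $K$, and let $V^n$ solve the equation with force $F_n$ and a fixed initial law. Then the laws of $V^n$ are tight, and every limit solves (\ref{sde}).

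Indeed, by Gronwall's inequality the processes $X^n_t=\int_0^tF_n(r,V^n_r)dr$ have tight Lipschitz constants on bounded intervals. Along a subsequence, $(V^n_0,X^n,B)$ thus converges in law to a triple $(V_0,X,B)$. Here $B$ is a Cauchy process in the joint filtration, and $|\dot X|\leq K(1+|V|)$ for $V=V_0+X+B$. On the event that the path stays in a large ball, (\ref{kry}) applies to both $V^n$ and $V$. It allows us to replace $F_n$ and $F$, with an arbitrarily small error, by one continuous function close to $F$ in $L^p$. Hence $X_t=\int_0^tF(r,V_r)dr$. Taking smooth bounded $F_n$, we see that (\ref{sde}) always has solutions.

\medskip\noindent
\textbf{Claim A.} \emph{Let $(s,v)$ be a Lebesgue point of $F$. For every solution started from $v$ at time $s$, the jump intensity is $\nu$, and for every $\delta>0$}
\be\label{char}
b_\delta(s,v)=F(s,v),\qquad D_\delta(s,v)=\int_{|y|\leq\delta}y\otimes y\,\nu(dy).
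\ee

\medskip
To prove this, translate $(s,v)$ to the origin and let $M$ bound $F$ for $|v|\leq1$. For $f\in C_c^\infty$, the function $Q=L_Ff-(L_Ff)(0,0)$ is bounded and has a Lebesgue point at the origin, with value zero. Fix $R>M$ and let $Rt<1$. By scaling, the probability that $V$ leaves the ball of radius $Rt$ before time $t$ is at most $\epsilon_R=P(\sup_{r\leq1}|B_r|\geq R-M)$. Thus (\ref{kry}) gives
\[
\frac1tE\int_0^t|Q(r,V_r)|\,dr\leq\epsilon_R\|Q\|_\infty
+C\Big(t^{-d-1}\int_0^t\!\int_{|v|\leq Rt}|Q|^p\,dv\,dr\Big)^{1/p}.
\]
Let $t\downarrow0$ and then $R\to\infty$. Dynkin's formula yields
\[
t^{-1}\big(Ef(V_t)-f(0)\big)\longrightarrow(L_Ff)(0,0).
\]
Functions $f$ vanishing near the origin identify the jump intensity. Next take $f=y\chi(y)$ and $f=y\otimes y\,\chi(y)$, with a smooth radial cutoff $\chi$ equal to one near the origin. The limits are $F(0,0)$ and $\int y\otimes y\,\chi\,d\nu$. Since spheres are $\nu$-null, vague convergence lets us replace $\chi$ by the sharp cutoff. By the symmetry of $\nu$ this does not change the first limit, and (\ref{char}) follows.

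For $d=1$ and $F=-\lambda v$ we recover the formulas of \cite{G}.

\section{From local characteristics to the probability law}

Before constructing counterexamples, we identify two situations in which there are none.

\medskip\noindent
\textbf{Claim B.} \emph{Solutions of (\ref{sde}) are unique in law if $\sup|F|<1$. They are also unique in law if $d=1$ and $F$ does not depend on time.}

\medskip
We claim no novelty for the methods of this section. The first statement uses a perturbation argument, as in \cite{T1,Ko}. The second uses the link with oblique reflection in the half-plane and its complex analysis, for which see \cite{T2,BCMR}. In both cases it suffices to prove that the initial law determines the one-time distributions \cite[Theorem 4.4.2]{EK}.

Let $M=\sup|F|<1$, and suppose first that $V_0$ has a bounded density $\rho_0$. The space-time Fourier transform of $\mu=1_{t>0}\,e^{-t}P(V_t\in dv)\,dt$ satisfies
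\[
\hat\mu(\tau,\xi)=\frac{\hat\rho_0(\xi)-i\xi\cdot\widehat{F\mu}(\tau,\xi)}{1+i\tau+|\xi|}.
\]
Mollification with a positive kernel preserves the inequality $|F\mu|\leq M\mu$. By Plancherel's theorem the mollified measures obey $\|\mu_\epsilon\|_2\leq C\|\rho_0\|_2+M\|\mu_\epsilon\|_2$, so $\mu\in L^2$. For two solutions the same formula gives $\|\mu_1-\mu_2\|_2\leq M\|\mu_1-\mu_2\|_2$, hence $\mu_1=\mu_2$. The initial time plays no role here.

For general initial laws we use \cite[Theorem 1.1]{Si}. It states that a bounded solution of $\partial_tu+F\cdot\nabla u+|\nabla|u=f$ is H\"older continuous at positive times, with bounds depending only on $d$, the elapsed time and the suprema of $|F|$, $|u|$, $|f|$. Let $F_n$ be mollifications of $F$, with transition operators $P^{F_n}_{s,t}$, and let $f\in C_c^\infty(\R^{1+d})$. By that theorem a subsequence of
\[
u_n(s,\cdot)=\int_s^\infty P^{F_n}_{s,t}f(t,\cdot)\,dt
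\]
converges locally uniformly to a bounded continuous $u$. Stability and the previous paragraph show that
\be\label{rep}
E\int_s^\infty f(t,V_t)\,dt=E\,u(s,V_s)
\ee
for every solution such that $V_s$ has a bounded density. Conditioning on sublevel sets of the density removes the boundedness assumption. By (\ref{kry}), every solution therefore satisfies (\ref{rep}) for almost all $s$, and by right continuity also at its initial time. This proves the first statement.

Now let $d=1$ and $F=F(v)$. By localization \cite[Section 4.6]{EK} we may assume $|F|\leq M$. Take two solutions with initial law $\mu_0$, fix $\alpha>0$, and let $\mu_j$, $j=1,2$, be the densities of $\int_0^\infty\alpha e^{-\alpha t}P(V^j_t\in dv)\,dt$. They belong to $L^1\cap L^q$ by (\ref{kry}). Write $|\nabla|=\partial_vH$, where $H$ is the Hilbert transform. Integrating the forward equation once, we get
\[
H\mu_j+F\mu_j=R_j,\qquad R_j(v)=\alpha\,(\mu_0-\mu_j)((-\infty,v]).
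\]
There is no integration constant, since the left side is in $L^q$.

Denote by $\mathcal P$ the Poisson extension to the half-plane $\{v+iy:y>0\}$. Let $\zeta_j=\mathcal P[\mu_j+iH\mu_j]$, a holomorphic function with positive real part. Let $\eta$ be a zero-free holomorphic function with $\arg\eta=\mathcal P[\arctan F]$. Choose $\tau<1$ with $\arctan M<\pi\tau/2$. Then $|\eta|^{1/\tau}$ is comparable to the positive harmonic function $\re\eta^{1/\tau}$. It follows that $\re\eta\geq cy^\tau$ on bounded sets, and that $\eta$ is the Poisson integral of its boundary values. These have the form $n(1+iF)$ with $n\geq0$.

The product $\Theta_j=\eta\zeta_j$ satisfies $\im\Theta_j=nR_j$ almost everywhere on the boundary, and $|\arg\Theta_j|\leq\pi(1+\tau)/2<\pi$. Hence $\Theta_j/(1+\epsilon\Theta_j)$ is bounded and holomorphic. Its imaginary part, $\im\Theta_j/|1+\epsilon\Theta_j|^2$, is dominated on the boundary by $Cn$, uniformly in $\epsilon>0$. Letting $\epsilon\downarrow0$ in its Poisson representation gives $\im\Theta_j=\mathcal P[nR_j]$.

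The difference $R=R_1-R_2$ is continuous and vanishes at infinity. Its extension satisfies $(\partial_v-i\partial_y)\mathcal P[R]=\alpha(\zeta_2-\zeta_1)$. The derivative of $\mathcal P[R]$ along the vector field $i\eta$ is therefore
\[
\alpha\,\im(\Theta_1-\Theta_2)=\alpha\,\mathcal P[nR].
\]
Suppose that $R$ attains a positive maximum at $v_0$. In a small half-disc about $v_0$ we have
\[
\mathcal P[nR]\geq\tfrac12R(v_0)\re\eta-Cy\geq c'y^\tau-Cy>0 .
\]
Integral curves of $i\eta$ move upwards, with $|dv/dy|\leq M$. Follow them from $v_0+i\epsilon$ to a fixed small height, and let $\epsilon\downarrow0$. We obtain an interior point at which $\mathcal P[R]\geq\max R$, contrary to the strong maximum principle. Exchanging the two solutions gives $R=0$. Thus $\mu_1=\mu_2$ for every $\alpha$, and Claim B is proved.

\section{From oscillating forces to effective drifts}

Call a force \emph{regular} if it is smooth and all its derivatives of positive order are bounded. Equation (\ref{sde}) then has a unique solution, which depends smoothly on the starting point. Its transition operators $P^F_{s,t}$ are Feller: they preserve the space $C_0$ of continuous functions vanishing at infinity, and $P^F_{s,t}f(v)$ is jointly continuous in $(s,t,v)$. For $f\in C_c^\infty$, the function $u(s,v)=P^F_{s,t}f(v)$ solves $\partial_su+L_Fu=0$. Its $v$-derivatives of all orders are bounded, uniformly for $0\leq s\leq t\leq T$.

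We fix a dense sequence $f_k$ in $C_0$ and compare two families of transition operators by
\[
\dist(P,P')=\sum_{k\geq1}2^{-k}\min\Big\{1,\sup_{0\leq s\leq t\leq k}\|P_{s,t}f_k-P'_{s,t}f_k\|_\infty\Big\}.
\]
From now on $\av{\cdot}$ is the mean over an angle $\theta\in\R/2\pi\mathbb Z$, and $H$ is the Hilbert transform in $\theta$. Thus $H1=0$, $H\cos n\theta=\sin n\theta$ and $H\sin n\theta=-\cos n\theta$ for $n\geq1$. We have $|\partial_\theta|=H\partial_\theta$, and $\phi+iH\phi$ extends holomorphically to the unit disc.

A force that oscillates rapidly in the variable $v_j-ct$ acts through its average against the stationary density $m$ of the fast phase. This principle is familiar in homogenization, also for operators of order one \cite{BCT,CGT}. We need the following explicit version.

\medskip\noindent
\textbf{Claim C.} \emph{Let $F$ be regular. Fix a coordinate $j$ and a speed $c\in\R$. Let $G(t,v,\theta)\in\R^d$ and $m(t,v,\theta)>0$ be smooth, with $G=F$ and $m=1$ for large $|v|$. Assume that}
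\be\label{cell}
\av m=1,\qquad \av{mG}=F,\qquad Hm+(G_j-c)\,m=F_j-c .
\ee
\emph{If $F^N$ are regular forces and $F^N(t,v)-G(t,v,N(v_j-ct))\to0$ uniformly as $N\to\infty$, then $\dist(P^{F^N},P^F)\to0$.}

\medskip
Indeed, put $\gamma=G_j-c$. By (\ref{cell}), the function
\[
z=m(1-i\gamma)=m+iHm-i(F_j-c)
\]
extends holomorphically to the disc, with positive real part. Let $r$ be any component of $F-G$. Since $\av{mr}=0$, the function $-i\,(mr+iH(mr))/z$ is holomorphic and vanishes at the centre. It therefore equals $\phi+iH\phi$ for a real $\phi$ of mean zero. Multiplying by $z$ and taking imaginary parts, we find $-H\phi+\gamma\phi=r$. The mean-zero primitives of these functions $\phi$ form a vector $\psi(t,v,\theta)$. It is smooth, vanishes for large $|v|$, and solves
\be\label{corr}
-|\partial_\theta|\psi+\gamma\,\partial_\theta\psi=F-G .
\ee

Take $f\in C_c^\infty$ and $u=P^F_{s,t}f$, and set
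\[
\Xi=\psi\cdot\nabla u,\qquad u^N(s,v)=u(s,v)+N^{-1}\Xi(s,v,N(v_j-cs)).
\]
Expand $\Xi=\sum_n\Xi_n(s,v)e^{in\theta}$. Since $\big||\xi+nNe_j|-N|n|\big|\leq|\xi|$, we have
\[
\big\||\nabla|(u^N-u)-|\partial_\theta|\Xi\big\|_\infty\leq\frac CN\sum_n\int|\xi|\,|\hat\Xi_n(s,\xi)|\,d\xi=O(N^{-1}),
\]
where $|\partial_\theta|\Xi$ is evaluated at $\theta=N(v_j-cs)$. Also $\nabla u^N$ is bounded uniformly in $N$. Hence, by (\ref{corr}),
\[
(\partial_s+L_{F^N})u^N=(G-F)\cdot\nabla u-|\partial_\theta|\Xi+\gamma\,\partial_\theta\Xi+o(1)=o(1),
\]
uniformly in $v$ and $0\leq s\leq t\leq T$. As $u^N-u=O(N^{-1})$, Dynkin's formula gives $P^{F^N}_{s,t}f\to u$ with the same uniformity. Density of $C_c^\infty$ in $C_0$ completes the proof.

On the line, (\ref{cell}) can be solved in closed form. For any smooth $\omega$ with values in $(-\pi/2,\pi/2)$, it is satisfied by
\be\label{tan}
G=c+\tan\omega,\qquad m=\frac{e^{H\omega}\cos\omega}{\cos\av\omega},\qquad F=c+\tan\av\omega .
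\ee
The reason is that $m(1-i\tan\omega)=e^{-i(\omega+iH\omega)}/\cos\av\omega$ is holomorphic, with value $1-i\tan\av\omega$ at the centre.

\section{Local characteristics of the perturbed Ornstein-Uhlenbeck-Cauchy process}

We now add a bounded force to linear friction:
\be\label{ouc}
dV_t=[-\lambda V_t+g(t,V_t)]\,dt+dB_t .
\ee
The value $\lambda=0$ is allowed, and then the whole force is bounded.

\medskip\noindent
\textbf{Claim D.} \emph{Let $d\geq1$, $\lambda\geq0$ and $r>0$. There is a Borel field $g$, with $|g|\leq3$ and $g=0$ for $|v|\geq r$, such that (\ref{ouc}) is solved by two Markov families with Feller transition operators. Started at time $0$ from any common point, the two processes have different laws. Moreover:}

\emph{(a) If $d\geq2$, then $g$ is time-independent, divergence-free in the sense of distributions, and $C^\infty$ outside a compact null set in $\R^d$. Both families are time homogeneous. If $\lambda>0$, each has an invariant probability density, and they have none in common.}

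\emph{(b) If $d=1$, then $g$ vanishes unless $0<t<1$, and is $C^\infty$ outside a compact null set in the $(t,v)$ plane.}

\medskip
We start from two slightly different regular forces and modify both repeatedly. Each modification leaves the two dynamics almost unchanged, but confines the difference of the forces to a smaller set. The strategy of two approximating sequences with one limit is that of Nadirashvili \cite{Na} and Safonov \cite{Sa}, who treated diffusions with a measurable diffusion matrix in $d\geq3$. Removing a defect by successive oscillations is also the principle of convex integration, which has been applied to unbounded drifts with Brownian noise \cite{LR}. The new ingredient is a pair of explicit modifications that keep the force bounded and reduce the supremum of the difference.

We may decrease $r$ whenever convenient. We shall construct regular forces $F_n$, $F_n'$ and bounded open sets $O_n$, with $F_n'-F_n$ compactly supported in $O_n$. The sets lie in $\R^d$ in case (a) and in the $(t,v)$ plane in case (b). The initial forces $F_1\neq F_1'$ are fixed first. For any given $\varepsilon>0$, the later ones will satisfy, with a constant $\vartheta<1$,
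\begin{gather}
\overline{O_{n+1}}\subset O_n,\qquad |O_{n+1}|\leq\tfrac23|O_n|,\label{i1}\\
F_{n+1}=F_n\ \text{ outside }O_n,\qquad |F_{n+1}+\lambda v|\leq3,\label{i2}\\
\|F'_{n+1}-F_{n+1}\|_\infty\leq\vartheta\,\|F'_n-F_n\|_\infty,\label{i3}\\
\dist(P^{F_{n+1}},P^{F_n})+\dist(P^{F'_{n+1}},P^{F'_n})\leq2^{-n}\varepsilon .\label{i4}
\end{gather}
At each step we choose $\chi\in C_c^\infty(O_n)$, $0\leq\chi\leq1$, equal to one on an open neighbourhood $O$ of the support of $F_n'-F_n$.

\medskip
\emph{Consider first $d\geq2$.} Let $A=\{\theta:|\sin\theta|>|\cos\theta|\}$. We need smooth profiles $S$ and $k$ of mean zero such that $S=0$ on $A$, $k$ is compactly supported in $A$, and
\be\label{prof}
\sup|S|<3,\qquad |k|\leq1,\qquad \Gamma:=\av{Sh}>1,\quad\text{where }h=-Hk .
\ee
To find them, take the square waves $S_0=1_{A^c}\,\mathrm{sgn}\cos\theta$ and $k_0=1_A\,\mathrm{sgn}\sin\theta$. With $s_n=\frac4{\pi n}\sin\frac{n\pi}4$, we have
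\[
S_0=\sum_{n\text{ odd}}s_n\cos n\theta,\qquad
-Hk_0=\sum_{n\text{ odd}}s_n\sin\tfrac{n\pi}2\,\cos n\theta .
\]
Therefore
\[
\av{-S_0Hk_0}=\frac4{\pi^2}\Big(1-\frac19+\frac1{25}-\cdots\Big)>\frac{32}{9\pi^2}>\frac13 .
\]
Multiply $3S_0$ and $k_0$ by a smooth $\pi$-periodic function with values in $[0,1)$, which vanishes near the jumps and is close to $1$ in $L^2$. The products have mean zero and satisfy (\ref{prof}). Note that $Hh=k$ and $Sk=0$.

Take $r$ so small that $1+\lambda^2r^2<\Gamma$. Start with $O_1=\{|v|<r\}$, $F_1=-\lambda v$ and $F_1'=F_1+a_1e_1$, where $a_1\in C_c^\infty(O_1)$ is nonnegative, nonzero and small. Suppose inductively that
\[
F_n=-\lambda v\ \text{ on }O_n,\qquad F_n'=F_n+a_ne_l,
\]
where $\{j,l\}=\{1,2\}$. We use the phase $\theta=Nv_j$, so $c=0$. Write $\beta$ for the $j$-th component of $F_n$, and define
\be\label{step}
\begin{aligned}
m&=1,& G&=F_n+\chi S\,e_l,\\
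m'&=1+\frac{a_n}{\Gamma}(h+\beta k),\qquad& G'&=G-\frac{(1+\beta^2)\,a_nk}{\Gamma m'}\,e_j .
\end{aligned}
\ee
For small $a_n$ we have $m'>0$. The pair $(G,m)$ clearly satisfies (\ref{cell}) with $F=F_n$. The pair $(G',m')$ satisfies it with $F=F_n'$, since $\av{m'}=1$ and
\begin{align*}
\av{m'G'}&=F_n+\frac{\chi a_n}\Gamma\av{Sh}\,e_l=F_n',\\
Hm'+G'_jm'&=\frac{a_n}\Gamma(k-\beta h)+\beta+\frac{a_n}\Gamma(\beta h-k)=\beta .
\end{align*}
Thus the common shear $\chi Se_l$ averages to zero for one process and to $a_ne_l$ for the other. The only difference between $G$ and $G'$ is a transverse force, which acts where the shear vanishes.

Let $\tilde S$ be a periodic primitive of $S$, and put $\Sigma=N^{-1}\chi(v)\tilde S(Nv_j)$. Define
\begin{gather*}
F_{n+1}=F_n+(\partial_j\Sigma)\,e_l-(\partial_l\Sigma)\,e_j,\qquad F'_{n+1}=F_{n+1}+a_{n+1}e_j,\\
a_{n+1}=-\frac{(1+\beta^2)\,a_nk}{\Gamma+a_n(h+\beta k)}\bigg|_{\theta=Nv_j},\qquad
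O_{n+1}=O\cap\{Nv_j\in A\}.
\end{gather*}
The increment $F_{n+1}-F_n$ is divergence-free and vanishes on $O_{n+1}$, while $a_{n+1}\in C_c^\infty(O_{n+1})$. The inductive hypothesis is therefore reproduced, with $j$ and $l$ exchanged.

Fix $\vartheta$ strictly between $(1+\lambda^2r^2)/\Gamma$ and $1$. Since $|\beta|\leq\lambda r$ on $O_n$, both $m'>0$ and (\ref{i3}) hold whenever $\|a_n\|_\infty$ is below a threshold independent of $n$ and $N$. We take $a_1$ below this threshold, and (\ref{i3}) keeps all $a_n$ there.

The new forces differ from $G(v,Nv_j)$ and $G'(v,Nv_j)$ by $O(N^{-1})$. For large $N$, this gives (\ref{i2}) by (\ref{prof}), and (\ref{i4}) by Claim C. Finally, $|O_{n+1}|\to|O|/2$ as $N\to\infty$, which gives (\ref{i1}).

\medskip
\emph{Now let $d=1$.} There is no transverse direction, and we use travelling waves instead. Choose $\chi_0\in C_c^\infty((0,1)\times(-r,r))$, $0\leq\chi_0\leq1$, equal to one on a nonempty open set $O_1$. Put $F_1=-(1-\chi_0)\lambda v+\chi_0/2$ and $F_1'=F_1+a_1$, with a small nonzero $a_1\in C_c^\infty(O_1)$.

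The inductive hypothesis is that $F_n$ is constant on $O_n$, equal to $1/2$ or $-1/2$, and that $F_n'=F_n+a_n$. The reflection $F(t,v)\mapsto-F(t,-v)$ exchanges the two signs, so it suffices to treat $1/2$.

Take $c=-3/2$. Under (\ref{tan}), the forces $-1/2$, $1/2$ and $3$ correspond to the angles
\[
\omega_-=\frac\pi4,\qquad\omega_0=\arctan2,\qquad\omega_+=\arctan\frac92 .
\]
The Taylor series of the arctangent gives
\[
\frac{\omega_+-\omega_0}{\omega_+-\omega_-}=\frac{\arctan(1/4)}{\arctan(7/11)}>\frac{0.244}{0.572}>0.42 .
\]
Let $A$ now be an open arc occupying the fraction $0.42$ of the circle. By the last inequality there is a smooth $\Omega(\theta)$ with
\[
\omega_-\leq\Omega<\omega_+,\qquad\Omega=\omega_-\ \text{ on }A,\qquad\av\Omega=\omega_0 .
\]
Since $0.42\cdot2.4>1$, there is also $k\in C_c^\infty(A)$ with $0\leq k\leq2.4$ and $\av k=1$. The number $M_0=c+\max\tan\Omega$ lies in $[1/2,3)$, and we take $r$ with $\lambda r\leq3-M_0$.

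Define
\begin{align*}
\omega&=\arctan(F_n-c)+\chi\,(\Omega-\omega_0),\\
\omega'&=\omega+[\arctan(2+a_n)-\arctan2]\,k .
\end{align*}
Their means are $\arctan(F_n-c)$ and $\arctan(F_n'-c)$. With $\theta=N(v-ct)$, set
\[
F_{n+1}=c+\tan\omega,\qquad F'_{n+1}=c+\tan\omega',\qquad O_{n+1}=O\cap\{\theta\in A\}.
\]
On $O_n$ the force $F_{n+1}$ takes values in $[-1/2,M_0]$, which gives (\ref{i2}). On $O_{n+1}$ it equals $-1/2$. The new difference is compactly supported in $O_{n+1}$ and equals
\[
a_{n+1}=\tan\Big(\frac\pi4+[\arctan(2+a_n)-\arctan2]\,k\Big)-1=\frac25\,k\,a_n+O(a_n^2).
\]
As $\frac25k\leq0.96$, (\ref{i3}) holds at every step with $\vartheta=0.97$, provided $a_1$ is small enough. For large $N$, (\ref{i4}) follows from (\ref{tan}) and Claim C, and (\ref{i1}) follows from $|O_{n+1}|\to0.42\,|O|$.

\medskip
\emph{We pass to the limit in both cases at once.} By (\ref{i1}), the set $Z=\bigcap_nO_n$ is compact and has measure zero. By (\ref{i2}), all the forces with index at least $n$, primed or not, coincide outside $O_n$. Both sequences therefore converge off $Z$ to the same force $-\lambda v+g$, which is smooth there. We put $g=0$ on $Z$. Then $|g|\leq3$ and $g$ has the required support. In case (a), $g$ is a bounded almost everywhere limit of divergence-free fields, hence divergence-free.

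By (\ref{i4}), the families $P^{F_n}$ and $P^{F_n'}$ converge on $C_0$, uniformly on bounded time intervals. Their limits $P$ and $P'$ are Feller, and
\be\label{near}
\dist(P,P^{F_1})+\dist(P',P^{F_1'})\leq\varepsilon .
\ee
By (\ref{i2}) and (\ref{i3}), all our forces have a common growth constant. The stability property shows that, from any starting point, each of the two sequences of processes has a limit solving (\ref{ouc}). Convergence on $C_0$ identifies its finite-dimensional distributions as those of the Markov family $P$, respectively $P'$.

Since $F_1\neq F_1'$ are smooth, Claim A gives $P^{F_1}\neq P^{F_1'}$. For $\varepsilon<\dist(P^{F_1},P^{F_1'})$, it follows from (\ref{near}) that $P\neq P'$.

To see that every starting point detects the difference, note that for any solution the measure $P(V_t\in dv)\,dt$ charges every nonempty open subset of $(0,\infty)\times\R^d$. Otherwise, for a nonzero test function $f\geq0$ supported in an uncharged open set, Dynkin's formula would give
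\[
0=E\int_0^\infty(\partial_t+L_F)f(t,V_t)\,dt=E\int_0^\infty\!\!\int f(t,V_t+y)\,\nu(dy)\,dt>0 .
\]
Suppose the two laws agreed for some starting point at time $0$. The Markov property would give $P_{s,t}f(V_s)=P'_{s,t}f(V_s)$ almost surely, for all $s<t$ and $f\in C_0$. Full support and continuity would then imply $P=P'$, a contradiction.

It remains to treat invariant densities in case (a) with $\lambda>0$. The function $\ell(v)=(1+|v|^2)^{1/4}$ satisfies $L_{-\lambda v+g}\,\ell\leq C-\lambda\ell/2$, with $C$ independent of $\varepsilon$. By the Krylov-Bogolyubov argument both semigroups have invariant probability measures. All such measures satisfy $\int\ell\,d\mu\leq2C/\lambda$, and they have densities by (\ref{kry}).

Suppose that $P$ and $P'$ shared such a measure along a sequence $\varepsilon\to0$. By tightness and (\ref{near}), a weak limit $\mu$ would be invariant for both $P^{F_1}$ and $P^{F_1'}$. Subtracting the two stationary equations gives $\int a_1\partial_1f\,d\mu=0$ for all $f\in C_c^\infty$. With $f=v_1$ on $O_1$ this reads $\int a_1\,d\mu=0$, which contradicts full support. Hence for small $\varepsilon$ there is no common invariant measure, and Claim D is proved.

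\medskip
By Claim A, the two processes have the same forward drift, the same truncated second moment and the same jump intensity at every point outside $Z$, for every cutoff. Neither spends positive time in $Z$. Yet in case (a) with $\lambda>0$ they supply two different probability densities that solve, in the sense of distributions, the same stationary Fokker-Planck equation
\[
|\nabla|\rho+\nabla\cdot[(-\lambda v+g)\rho]=0 .
\]

If the noise has characteristic exponent $\sigma^2|\xi|$, as in \cite{G}, a change of the time unit turns our bounds $1$ and $3$ into $\sigma^2$ and $3\sigma^2$. The amplitude at which bounded forces cease to determine the motion thus lies between these values in every dimension. We have not found its exact value.

The ambiguity also affects smooth approximations. The forces $F_n$ and $F_n'$ both equal $-\lambda v+g$ outside sets of vanishing measure, and by (\ref{i3}) their difference tends to zero uniformly. Their dynamics nevertheless stay a fixed distance apart. A model with Cauchy noise and a large discontinuous force may therefore require a choice of regularization in addition to its local characteristics.

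\begin{thebibliography}{99}

\bibitem{G} P. Garbaczewski, Local characteristics of random motion, arXiv preprint, November 2000.

\bibitem{GO} P. Garbaczewski, R. Olkiewicz, Ornstein-Uhlenbeck-Cauchy process, J. Math. Phys. 41 (2000), 6843.

\bibitem{KS} F. K\"uhn, R. L. Schilling, On the domain of fractional Laplacians and related generators of Feller processes, J. Funct. Anal. 276 (2019), 2397.

\bibitem{CW} Z.-Q. Chen, L. Wang, Uniqueness of stable processes with drift, arXiv:1309.6414.

\bibitem{TTW} H. Tanaka, M. Tsuchiya, S. Watanabe, Perturbation of drift-type for L\'evy processes, J. Math. Kyoto Univ. 14 (1974), 73.

\bibitem{Ko} T. Komatsu, On the martingale problem for generators of stable processes with perturbations, Osaka J. Math. 21 (1984), 113.

\bibitem{CMP} P.-\'E. Chaudru de Raynal, S. Menozzi, E. Priola, Weak well-posedness of multidimensional stable driven SDEs in the critical case, arXiv:2001.04211.

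\bibitem{T1} M. Tsuchiya, On a small drift of Cauchy process, J. Math. Kyoto Univ. 10 (1970), 475.

\bibitem{Si} L. Silvestre, H\"older estimates for advection fractional-diffusion equations, Ann. Sc. Norm. Super. Pisa Cl. Sci. 11 (2012), 843; arXiv:1009.5723.

\bibitem{HZ} Z. Hao, X. Zhang, Krylov estimates for kinetic pure-jump It\^o processes, arXiv:2612.43369.

\bibitem{T2} M. Tsuchiya, On the stochastic differential equation for a two-dimensional Brownian motion with boundary conditions, J. Math. Soc. Japan 32 (1980), 233.

\bibitem{BCMR} K. Burdzy, Z.-Q. Chen, D. Marshall, K. Ramanan, Obliquely reflected Brownian motion in non-smooth planar domains, arXiv:1512.02323.

\bibitem{EK} S. N. Ethier, T. G. Kurtz, \emph{Markov Processes: Characterization and Convergence}, Wiley, New York, 1986.

\bibitem{BCT} M. Bardi, A. Cesaroni, E. Topp, Cauchy problem and periodic homogenization for nonlocal Hamilton-Jacobi equations with coercive gradient terms, arXiv:1806.05930.

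\bibitem{CGT} A. Ciomaga, D. Ghilli, E. Topp, Periodic homogenization for weakly elliptic Hamilton-Jacobi-Bellman equations with critical fractional diffusion, arXiv:2002.09252.

\bibitem{Na} N. Nadirashvili, Nonuniqueness in the martingale problem and the Dirichlet problem for uniformly elliptic operators, Ann. Scuola Norm. Sup. Pisa Cl. Sci. 24 (1997), 537.

\bibitem{Sa} M. V. Safonov, Nonuniqueness for second-order elliptic equations with measurable coefficients, SIAM J. Math. Anal. 30 (1999), 879.

\bibitem{LR} H. L\"u, M. R\"ockner, Sharp non-uniqueness in law for stochastic differential equations on the whole space, arXiv:2510.08248.

\end{thebibliography}

\end{document}
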